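\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\FF}[1]{\mathbb{F}_{#1}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Sylvester's problem with arbitrary block size]{A polynomial bound for Sylvester's problem with arbitrary block size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ such that, for every $k\geq3$ and every $v\geq k^C$ with $v\equiv k\pmod{k(k-1)}$, the $k$-subsets of a $v$-set can be partitioned into resolvable Steiner systems $S(2,k,v)$. Without resolvability, the same holds for every $v\geq k^C$ that satisfies the divisibility conditions for a single system. The threshold is best possible apart from the value of $C$. The threshold previously available was at least doubly exponential in $k$.
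\end{abstract}

\maketitle

\section{Introduction}

Let $3\leq k<v$. A \emph{Steiner system} $S(2,k,v)$ consists of $v$ points and a family of $k$-sets of points, called \emph{blocks}, with any two points in exactly one block. Its existence requires $k-1\mid v-1$ and $k(k-1)\mid v(v-1)$, and such a $v$ is called \emph{admissible}. The system is \emph{resolvable} if its blocks can be divided into \emph{parallel classes}, each of which partitions the points. This requires $v\equiv k\pmod{k(k-1)}$.

A \emph{large set} LS$(2,k,v)$ is a partition of all $k$-subsets of a $v$-set into Steiner systems $S(2,k,v)$. It has $\binom{v-2}{k-2}$ members. We write LRS$(2,k,v)$ when every member is resolvable. Thus an LRS$(2,3,v)$ is a large set of Kirkman triple systems, or LKTS$(v)$.

Sylvester asked for an LKTS$(15)$, and the general case $k=3$ led to a long series of direct and recursive constructions. A recent one is due to C.~Wang~\cite{Wang}, whose paper surveys the others and proposes an asymptotic decomposition theorem as a second route. L.~Wang, Zhou and Chang~\cite{WZC} have now completed the case $k=3$, in combination with a companion paper. Table~\ref{tab:known} lists the main existence results.

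\begin{table}[ht]
\centering
\caption{Known large sets of Steiner $2$-designs.}
\label{tab:known}
\begin{tabular}{lrc}
\hline
Large set & Authors & Year\\
\hline
LRS$(2,3,9)$ & Kirkman~\cite{Kirkman} & 1850\\
LRS$(2,3,15)$ & Denniston~\cite{Denniston} & 1974\\
LS$(2,4,13)$ & Chouinard~\cite{Chouinard} & 1983\\
LS$(2,3,v)$, admissible $v\neq7$ & Lu~\cite{Lu}, Teirlinck~\cite{Teirlinck} & 1983--91\\
LRS$(2,4,16)$ & Mathon~\cite{Mathon} & 1997\\
LS$(2,k,v)$, admissible $v\geq v_0(k)$ & Keevash~\cite{K2} & 2018\\
LRS$(2,3,v)$, $v\equiv3\pmod 6$ & Wang, Zhou and Chang~\cite{WZC} & 2026\\
\hline
\end{tabular}
\end{table}

For general $k$, the strongest result is that of Keevash~\cite{K2}. His decomposition theorem also yields an LRS$(2,k,v)$ for fixed $k$ and large $v$, as we check in the proof of Theorem~\ref{thm:main}. No value of $v_0(k)$ is given, and the hypotheses of that theorem can hold only when $v$ is at least doubly exponential in $k$. The earlier theorem of Lovett, Rao and Vardy~\cite{LRV} concerns large sets of designs of high index, and does not reach Steiner systems. In the other direction, Fisher's inequality gives only $v\geq k^2-k+1$.

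In this paper we show that the true threshold is polynomial. Theorem~\ref{thm:main} provides an absolute constant $C$ such that, for all $k\geq3$ and $v\geq k^C$, an LS$(2,k,v)$ exists if and only if $v$ is admissible, and an LRS$(2,k,v)$ exists if and only if $v\equiv k\pmod{k(k-1)}$.

We first build the right number of Steiner systems, which together cover almost every $k$-set once. They consist mostly of transversal designs, and transversal designs on the same groups can be exchanged freely between systems. The remaining error is a trade. We write it as a sum of small trades, and use the exchanges to bring these into systems where they can be performed. Every configuration involved has size polynomial in $k$.

Several ingredients are adapted from earlier work. Absorbers for graph decompositions are due to Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, and ours follows Keevash's clique exchange method~\cite{Kshort}. Pods go back to Graver and Jurkat~\cite{GJ}, and their polynomial notation to Graham, Li and Li~\cite{GLL}. The idea of gaining resolvability by inflation is due to Rees~\cite{Rees}.

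Section~2 collects the basic tools. Section~3 completes sparse partial designs, and Section~4 decomposes sparse trades. In Section~5 we construct the large sets.

\section{Auxiliary structures}

Logarithms are to base $2$, and implied constants are absolute. We treat the \emph{resolvable case} and the \emph{plain case} together. In the plain case, everything said about days is to be ignored.

\begin{defn}
A \emph{host} of order $n$ is a graph whose vertices are $n$ \emph{points} and between $n/(2k)$ and $n$ \emph{days}, and in which two vertices are adjacent unless both are days. A \emph{clique} is a complete graph on $k$ points and one day, and its \emph{block} is its set of points. A \emph{packing} is a family of edge-disjoint cliques. It is a \emph{decomposition} of the union of its edges.
\end{defn}

Let $\Gamma_v$ be the host with $v$ points and $(v-1)/(k-1)$ days. Its decompositions are the Steiner systems that we want, the days being the parallel classes.

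A graph is \emph{divisible} if there are integers $d(x)$ such that each point $x$ is adjacent to $(k-1)d(x)$ points and to $d(x)$ days, each day $x$ has degree $kd(x)$, and $k$ divides the sum of $d(x)$ over the points. Graphs with a decomposition are divisible, and removing a divisible subgraph preserves divisibility. The conditions on $v$ in the introduction say that $\Gamma_v$ is divisible. A spanning subgraph of a host has \emph{deficiency} at most $D$ if it misses at most $D$ edges at each vertex.

\begin{lemma}\label{lem:LLL}
Let $X_i$ be finitely many independent random variables. Suppose that certain bad events are each determined by at most $s$ of them, and that the bad events involving any one variable have total probability at most $1/(8s)$. Consider also $t$ sums of the form $Y=\sum_if_i(X_i)$ with $0\leq f_i\leq\beta$. Then there is an outcome with no bad event in which each of these sums satisfies $Y\leq3\EE Y+\beta\log(2t)$.
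\end{lemma}
\begin{proof}
The Lov\'asz local lemma applies with weight $2\Pr(A)$ on each bad event $A$. It also shows that conditioning on the absence of bad events multiplies the probability of an event determined by $j$ variables by at most $(1-1/(4s))^{-j}\leq2^j$; see~\cite{HSS}. Since $2^{Y/\beta}\leq\prod_i(1+f_i/\beta)$, the conditional expectation of $2^{Y/\beta}$ is at most $\prod_i(1+2\EE f_i/\beta)\leq2^{3\EE Y/\beta}$. Markov's inequality finishes the proof.
\end{proof}

An \emph{extension} of a host is a graph on its vertices, called \emph{old}, and on further points and days, called \emph{new}, in which no edge joins two old vertices or two days.

\begin{lemma}\label{lem:dense}
Let $G$ have deficiency at most $D\geq\log n$ in a host of order $n$. Let $s\geq k$, and suppose that $s^3D/n$ is less than a suitable absolute constant.
\begin{enumerate}
\item If $G$ is divisible, then the edges at any one vertex are covered by a packing in $G$ whose cliques all contain that vertex.
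\item Let $H$ be an extension with at most $Dn$ edges, old degrees at most $D$, and new degrees at most $s$. Its new vertices can be mapped to host vertices of the same type, outside any given $D$ vertices, so that its edges go to distinct edges of $G$ and its image has maximum degree $O(sD)$.
\item Take a family of edge-disjoint complete subgraphs of the host, each with at most $s$ vertices. After a suitable permutation of the points and of the days, every vertex lies in $O(s^2D)$ members that are not contained in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), split the neighbours of the vertex $x$ into sets of size $d(x)$, each consisting of points or of days. Attach these sets one at a time by perfect matchings. Each bipartite graph that arises misses at most $kD\leq d(x)/2$ edges at each vertex, so Hall's theorem applies.

For (2), map the new vertices independently and uniformly. A given edge fails to go to an edge of $G$ with probability $O(kD/n)$. It has the same image as a given edge with which it shares a new vertex with probability $O(k/n)$. The expected number of edges mapped to a fixed edge of $G$ is $O(k^2D/n)$. So the bad events at a variable have total probability $O(s^3D/n)$. The expected degrees of the image are $O(kD)$, and Lemma~\ref{lem:LLL} applies.

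For (3), remove $x$ from the members containing it. What remains is a union of at most $2s$ matchings. Under a random permutation, at least $t=\lceil22kD\rceil$ edges of one matching fall outside $G$ with probability at most $\binom nt(4kD/n)^t\leq2^{-t}$. Take a union bound, and add the at most $D$ missing edges at $x$ itself.
\end{proof}

A \emph{transversal design} TD$(j,t)$ is a partition of the edges of the complete $j$-partite graph with parts of size $t$ into copies of $K_j$. A TD$(j+1,t)$ is equivalent to a resolvable TD$(j,t)$. By the theorem of Chowla, Erd\H os and Straus~\cite{CES}, there is an absolute integer $C_0$ such that a TD$(j,t)$ exists whenever $j\geq3$ and $t\geq j^{C_0}$.

Put $g=(k+1)^{C_0}$. For $t\geq g$, the complete multipartite graph with $k^a$ parts of size $t$ splits into $(k^a-1)t/(k-1)$ parallel classes of $k$-sets. To see this, group the parts into $k$ equal sets, put a resolvable transversal design across them, and use induction inside all $k$ sets simultaneously.

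\begin{lemma}\label{lem:frame}
\begin{enumerate}
\item A host with $n\geq k^2g^2$ points and $n/(k-1)$ days has a packing whose union has deficiency $O(k^2\sqrt n)$.
\item Let $\kappa\geq k^2$ be a power of $k$. For some $g'=\kappa^{O(1)}$ the following holds. Divide a host into $\kappa$ parts, each with $g'$ points and $g'/(k-1)$ days, and let $F$ consist of the edges between different parts. Then every clique of $F$ lies in a decomposition of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take the design above with $\sqrt n/k<k^a\leq\sqrt n$ and $t=\lceil n/(k^a-1)\rceil$. Delete the $O(k\sqrt n)$ surplus vertices and the cliques through them.

For (2), one decomposition suffices by symmetry. Start with the design above on $\kappa$ parts of size $g$, which settles the plain case. Each of its blocks misses $\kappa-k$ parts. Each point outside a given part lies in $d=g(\kappa-k)/(k-1)$ blocks that miss that part. Put $s=(\kappa g)^{C_0}$, $R=ds$ and $T=(\kappa-k)s$, and replace each point $x$ by $\{x\}\times\mathbb Z_R\times[T]$.

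On each block $B$ take a resolvable TD$(k,T)$, and allot $s$ of its parallel classes $\lambda$ to each part that $B$ misses. If $x$ is outside part $i$, then exactly $R$ pairs $(B,\lambda)$ with $x\in B$ are allotted to $i$. Number them bijectively by elements $c(B,\lambda,x)\in\mathbb Z_R$. Regard the $R^2$ blocks of a TD$(\kappa g,R)$ as functions $\tau$ from the original points to $\mathbb Z_R$. For each $\tau$, and each block $\{(x,y_x):x\in B\}$ of $\lambda$, form the block
\[
\{(x,\tau(x)+c(B,\lambda,x),y_x):x\in B\}.
\]
Two points in different parts determine in turn $B$, the block of the TD$(k,T)$, and $\tau$. So they are covered exactly once. For fixed $i$ and $\tau$, the blocks allotted to $i$ partition the points outside part $i$. This gives $R^2$ days in each part, and $R^2=g'/(k-1)$ for $g'=gRT$.
\end{proof}

\section{A completion theorem}

We need to complete sparse packings in hosts of polynomial order. We begin with an absorber.

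\begin{lemma}\label{lem:absorber}
There is an absolute integer $c$ with the following property. If $L$ is a divisible graph of maximum degree at most $D$ in a host of order $n$, then there is an extension $H$ such that:
\begin{enumerate}
\item both $H$ and $L\cup H$ have decompositions;
\item $H$ has at most $k^cDn$ edges, old degrees at most $k^cD$, and new degrees at most $k^c$;
\item two old vertices with a common neighbour in $H$ are adjacent in $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify a graph with the sum of its edges. New vertices are created afresh each time they are introduced.

\emph{First stage.} List each vertex $x$ exactly $d(x)$ times. Cut the list into tuples $(x_i)$ of $k$ points and one day, allowing repetitions. For each tuple take a clique $Q=\{y_i\}$ of new vertices, let $Q_i$ be $Q$ with $y_i$ replaced by $x_i$, and subtract $\sum_iQ_i-(|Q|-1)Q$ from $L$. In the result every vertex has signed degree zero, both among the edges between points and among the edges between points and days.

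Each of these two signed graphs splits into closed walks $x_1\dots x_{2l}$ with alternating signs. For each walk take new vertices $y_1,\dots,y_{2l}$, with $y_{i+1}$ of the same type as $x_i$. The walk is a signed sum of the alternating $4$-cycles $x_ix_{i+1}y_{i+1}y_i$, for $i$ modulo $2l$, and $y_iy_{i+1}y_{2l-i}y_{2l+1-i}$, for $1\leq i<l$. An alternating cycle $xy-xy'-x'y+x'y'$ equals the sum of cliques $xyS-xy'S-x'yS+x'y'S$, where $S$ is a set of new vertices.

Thus $L$ is a signed sum of $k^{O(1)}Dn$ cliques. An old vertex lies in $k^{O(1)}D$ of them and a new vertex in $k^{O(1)}$. Two old vertices in one clique are adjacent in $L$.

\emph{Second stage.} Take a prime $p$ with $k<p\leq2k$, and evaluate polynomials at as many elements of $\FF p$ as a clique has vertices. The graphs of the polynomials of degree at most $1$ form a decomposition $\mathcal A$ of a complete multipartite graph, one of whose parts consists of days. The monic quadratics form a second decomposition $\mathcal B$. A member of $\mathcal A$ meets a member of $\mathcal B$ in at most two vertices.

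Identify each first-stage clique $Q$ with a member of $\mathcal A$ in an otherwise new copy of this graph. Replace $Q$ by $\sum\mathcal B-\sum(\mathcal A\setminus\{Q\})$. Now each edge with a second-stage end lies in one positive and one negative clique. Each other edge $e$ lies only in cliques made of $e$ and second-stage vertices, and these meet pairwise in $e$.

\emph{Third stage.} Pair up the cliques through $e$ with opposite signs, leaving one positive clique if $e\in L$. For a pair $Q^+,Q^-$, take a clique $Q^0$ made of $e$ and new vertices, and write $Q^+-Q^-=(Q^+-Q^0)+(Q^0-Q^-)$. For each of these two differences $Q-Q'$, take an otherwise new copy with $Q\in\mathcal A$ and $Q'\in\mathcal B$. Replace $Q-Q'$ by
\[
\textstyle\sum(\mathcal B\setminus\{Q'\})-\sum(\mathcal A\setminus\{Q\}),
\]
which does not use $e$.

Every edge now lies in at most one clique of each sign, and no negative clique has two old vertices. Let $H$ be the union of the negative cliques. The positive cliques decompose $L\cup H$. The bounds in (2) hold because each copy has $O(k^2)$ vertices. The old neighbours in $H$ of any vertex lie in a single first-stage clique, which gives (3).
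\end{proof}

\begin{theorem}\label{thm:complete}
There is an absolute constant $C_1$ such that, for $k\geq3$ and $n\geq k^{C_1}$, every divisible graph $G$ of deficiency at most $\sqrt n$ in a host of order $n$ has a decomposition.
\end{theorem}
\begin{proof}
Take $F$ from Lemma~\ref{lem:frame} with $\kappa=k^{c+10}$, and let $f=k^{O(1)}$ be its number of vertices. Divisibility shows that the host has $n/(k-1)+O(\sqrt n)$ days. By Lemma~\ref{lem:dense}(1), we can cover and delete $k^{O(1)}\sqrt n$ vertices so that those remaining can be identified with $V(F)\times X$ for some set $X$. By Lemma~\ref{lem:dense}(2), we can then remove a packing that covers all remaining edges inside the \emph{fibres} $V(F)\times\{x\}$. The deficiency is now $k^{O(1)}\sqrt n$.

Put $n'=|X|$, and take a prime $p$ between $n'^{1/100}$ and $2n'^{1/100}$. A random $n'$-subset of the projective space $\mathrm{PG}(100,p)$ meets every line in $\Omega(p)$ points. We identify $X$ with such a subset, and lines with their intersections with $X$. Every line then has at least $(f+1)^{C_0}$ points.

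For $\ell\subseteq X$, let $F_\ell$ have the edges $(i,x)(j,y)$, where $ij\in F$ and $x,y\in\ell$ are distinct. If $|\ell|\geq(f+1)^{C_0}$, a resolvable TD$(f,|\ell|)$ with one class on the diagonal splits $F_\ell$ into copies of $F$. By permuting $\ell$, we can include any copy $\{(i,x_i):i\in V(F)\}$ with distinct $x_i$.

Call a line $\ell$ \emph{damaged} if $F_\ell$ is not contained in the remaining graph. Apply Lemma~\ref{lem:dense}(3) to the lines. Apply it also to a packing from Lemma~\ref{lem:frame}(1) inside each of the $\kappa$ parts, and remove those cliques of these packings that lie in the remaining graph. What is left is $G_1\cup L$, where $G_1$ is the union of the $F_\ell$ over the undamaged lines. The graph $L$ is divisible and has no edge inside a fibre. Its degrees, and the number of damaged lines through any point of $X$, are at most some $D=k^{O(1)}p^3\sqrt n$.

Take $H$ from Lemma~\ref{lem:absorber}, and map its new vertices independently and uniformly to vertices of the same type. For each clique $Q$ in the decomposition of $H$, let $x_1,\dots,x_f$ be the second coordinates of its vertices, followed by independent uniform points of $X$. Let $b_1,\dots,b_f$ be distinct random points on the line through two distinct uniform points of $X$. Each pair $(b_i,b_j)$ with $i\ne j$ is then uniform. The \emph{spans} of $Q$ are the subspaces $\langle x_i,b_i,z\rangle$, where $z$ is another of these $2f$ points. At most one generator of a span comes from an old vertex, and we call that generator old. The bad events are:
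\begin{enumerate}
\item[(a)] two vertices of some $Q$ lie in the same part, or two of its $2f$ points coincide;
\item[(b)] a span contains a damaged line;
\item[(c)] spans of two different cliques contain a common line.
\end{enumerate}
Treat the extra choices for $Q$ as one variable. Each event then involves at most $2k+4$ variables. The events (a) at one variable have total probability at most $k^c((k+1)^2/\kappa+4f^2/n')$.

Fix a line $\ell$. If a span contains $\ell$, then any generator off $\ell$ confines the other two to a plane. So a span contains $\ell$ with probability $O(p^2/n')$ if it has an old generator on $\ell$, and with probability $O(p^4/n'^2)$ otherwise. There are $k^{O(1)}Dn$ spans, of which $k^{O(1)}D$ have a given old generator, and a span contains $O(p^2)$ lines. Hence the events (b), and the events (c) for cliques with no common new vertex, have total probability $k^{O(1)}p^6D/n$ at each variable.

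Suppose that two cliques share a new vertex. They share no other vertex. If both have old vertices, these are adjacent in $L$, and so lie in different fibres. A span of each therefore gives at least five generators, which are projectively independent except with probability $O(p^3/n')$. In that case the spans have no common line. Since $p^9/\sqrt n=O(n^{-0.4})$, Lemma~\ref{lem:LLL} gives an outcome with no bad event.

Fix $Q$. Let $U_i$ be the union of its spans $\langle x_i,b_i,z\rangle$. Let $\mathcal C$ consist of the lines in $U_i$ through $x_i$ or $b_i$, for all $i$. Every pair among the $2f$ points is covered by $\mathcal C$. For any other point $y$, each of the pairs $x_iy$ and $b_iy$ is covered if and only if $y\in U_i$. Consequently the permutation $\pi=\prod_i(x_i\ b_i)$ preserves the set of pairs covered by $\mathcal C$, and we may replace $\mathcal C$ by $\pi(\mathcal C)$. One member of $\pi(\mathcal C)$ contains $x_1,\dots,x_f$.

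The families $\mathcal C$ for different $Q$ are disjoint and consist of undamaged lines. So $G_1$ is an edge-disjoint union of graphs $F_\ell$, with a separate one containing the image of each $Q$. By Lemma~\ref{lem:frame}(2), $G_1$ has a decomposition containing all these images. Replace them by the image of the decomposition of $L\cup H$.
\end{proof}

\section{Trades}

From here until Theorem~\ref{thm:main}, we assume that $k\geq k_0$, that $v\geq k^C$, and that $\Gamma_v$ is divisible. Let $q$ be the power of $2$ with $v^\varepsilon\leq q<2v^\varepsilon$. The implied constants below do not depend on $\varepsilon$, $C$ or $k_0$. We can therefore choose $\varepsilon$ small, and then $C$ and $k_0$ large, so that
\[
k^{O(1)}\log v\leq q,\qquad q^{O(1)}\leq v^{0.01},\qquad q^{k/2}\geq v^{100}
\]
for each of the finitely many such expressions that occur.

Write $v=(m+1)q+q_0$ with $1\leq q_0\leq q$. Divide the points into \emph{groups}: the \emph{ordinary} groups $A_1,\dots,A_m$, each a copy of $\FF q$, and one group $Y$ of size $q+q_0$. A set is \emph{transversal} if its points lie in distinct groups, and \emph{special} otherwise. A \emph{box} consists of all transversal $k$-sets on $k$ given groups.

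\begin{defn}
A multiset of transversal $k$-sets is \emph{$\rho$-sparse} if every $(k-1)$-set lies in at most $\rho v$ members and every box contains at most $\rho q^k$ members.
\end{defn}

By double counting, a $j$-set with $j<k$ then lies in at most
\begin{equation}\label{eq:lambda}
\lambda_j=\rho v^{k-j}/(k-j)!
\end{equation}
members. Chernoff's inequality and a union bound give the following fact.

\begin{itemize}
\item[$(*)$] Suppose that independent choices each contribute $q^{O(1)}$ transversal sets, and that each set has expected multiplicity at most $\rho$, where $\rho\geq v^{-0.98}$. Then the result is $O(\rho)$-sparse with probability at least $1-1/v$.
\end{itemize}
The same holds for successive choices, if the expectations are computed from fixed upper bounds on the conditional probabilities.

We write a set as the product of its points. A \emph{trade} is an integer combination of $k$-sets in which the coefficients of the sets through any pair sum to zero. A \emph{$j$-pod} is an expression $gS$, where
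\[
g=\pm(a_1-b_1)\cdots(a_j-b_j),\qquad a_i\neq b_i,
\]
whose $2^j$ terms are transversal $k$-sets. We call $g$ its \emph{head} and the $(k-j)$-set $S$ its \emph{tail}. A sum of pods is $\rho$-sparse if the multiset of all their terms is.

\begin{lemma}\label{lem:pods}
Let $\rho\geq v^{-0.98}$. A trade $E$ whose terms form a $\rho$-sparse multiset is a $k^{O(1)}\rho$-sparse sum of $3$-pods.
\end{lemma}
\begin{proof}
For $j=0,1,2$, we convert a $\rho$-sparse sum of $j$-pods equal to $E$ into a $k^{O(1)}\rho$-sparse sum of $(j+1)$-pods. Replacing each $k$-set by the sum of its $j$-subsets sends $E$ to $0$ and $gS$ to $g$. Thus the heads sum to zero.

We claim that, after adding pairs $\{g,-g\}$, we can divide the heads into \emph{clusters} of bounded size, each with sum zero, so that every $j$-set is a term of $O(\lambda_j)$ heads. For $j=0$, pair opposite signs.

For $j\geq1$, an \emph{anchor} is a sequence $\mathbf z=(z_0,\dots,z_5)$ of points in distinct ordinary groups. There is a linear map $\phi_{\mathbf z}$ that fixes every head, and sends each transversal $j$-set $e$ to a sum of at most five heads on the points of $e$ and $\mathbf z$. For $j=1$, take $\phi_{\mathbf z}(a)=a-z_0$. For $j=2$, put $\psi(a)=az_1-z_1z_2+z_2z_0$, with $z_1,z_2$ interchanged if $a$ is in the group of $z_1$, and take
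\[
\phi_{\mathbf z}(ab)=ab-\psi(a)-\psi(b)+\psi(z_0).
\]
This signed graph has all degrees zero, so it splits into alternating closed walks $x_0x_1\dots$. Such a walk equals $\pm\sum_i(x_{2i+1}-z)(x_{2i}-x_{2i+2})$, where we choose $z\in\{z_3,z_4,z_5\}$ outside the groups of $a$ and $b$.

There are $O(v^4)$ possible heads. Share the copies of each as evenly as possible among the anchors. The sum of the share of $\mathbf z$ has $O(v^4)$ terms and is fixed by $\phi_{\mathbf z}$, so it is a sum of $O(v^4)$ heads. Add their negatives to this share, and add the heads themselves to the share of one fixed anchor. Now every share sums to zero.

For each head $g=\sum_e\pm e$ in the share of $\mathbf z$, form a cluster from $g$ and the heads that make up $-\sum_e\pm\phi_{\mathbf z}(e)$. The heads added in this way cancel in pairs within the share. A $j$-set can be a term of one of them only if it lies in $e\cup\mathbf z$. It is therefore a term of
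\[
O\Bigl(\sum_{i\leq j}\lambda_iv^{i-j}+v^{10}\Bigr)=O(\lambda_j)
\]
heads. This proves the claim.

Give each cluster a uniformly random tail $T$, on ordinary groups that its heads do not meet. A given $k$-set occurs as a term of the pods $gT$ with expected multiplicity $\binom kjO(\lambda_j)(k-j)!/v^{k-j}=O(k^2\rho)$. By $(*)$ we may assume that these terms are $O(k^2\rho)$-sparse. Subtracting the zero sums $\sum gT$ writes $E$ as a sum of differences $g(S-S')$ whose terms are $\rho'$-sparse, with $\rho'=O(k^2\rho)$.

For each difference choose a random tail $U$ on ordinary groups not met by $g$, $S$ or $S'$. Pass from $S$ to $U$, and from $S'$ to $U$, by replacing one point at a time in a random order. This writes $g(S-S')$ as a sum of $(j+1)$-pods. After $i$ replacements, a term $K$ has become a given set $K'$ with $|K\setminus K'|=i$ with probability at most $2\binom{k-j}{i}^{-1}i!/v^i$. By \eqref{eq:lambda}, there are at most $\binom ki\rho'v^i/i!$ such terms $K$. Since $\binom ki\leq k^2\binom{k-j}i$ for $i\leq k-j$, the new terms have expected multiplicity $O(k^3\rho')$. Apply $(*)$ again.
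\end{proof}

A set may occur in many of these pods, whereas the construction will be able to remove it only once. The next definition deals with this.

\begin{defn}
Let $K=x_1x_2x_3S$ be a $k$-set, and put $P=(x_1-\xi_1)(x_2-\xi_2)(x_3-\xi_3)S$. For each of the eight terms $J$ of $P$, with sign $\epsilon_J$, choose $s_{J,1},s_{J,2},s_{J,3}\in S$, all $24$ being distinct, and put
\[
P_J=\prod_{i=1}^3(s_{J,i}-\xi_{J,i})\cdot(J\setminus\{s_{J,1},s_{J,2},s_{J,3}\}).
\]
The $\xi_i$ and $\xi_{J,i}$ are $27$ further points, called \emph{symbols}. A \emph{pattern} is one of the four expressions $\pm(P-\sum_J\epsilon_JP_J)$, where the sum is over all $J$ or over all $J\neq K$. Its \emph{roots} are the points of $K$ and the symbols. The $54$ roots $x_i,\xi_i,s_{J,i},\xi_{J,i}$ are \emph{named}.
\end{defn}

A pattern is symmetric in its unnamed roots. Each of its terms other than $K$ is obtained from $K$ by replacing between one and six points by symbols.

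\begin{lemma}\label{lem:patterns}
Let $E$ be a $\rho$-sparse sum of $3$-pods, and suppose that its coefficients lie in $\{0,\pm1\}$. Then $E$ is a sum of patterns, with indeterminates as symbols, such that:
\begin{enumerate}
\item their sets $K$ form a $\rho$-sparse multiset, and each symbol is a root of at most eight patterns;
\item their negative terms without symbols are the negative terms of $E$, each taken once;
\item any two of their other negative terms have different sets of symbols.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each pod three symbols and substitute $a_i-b_i=(a_i-\xi_i)-(b_i-\xi_i)$. The pod becomes a sum of eight expressions $\pm P$, one for each of its terms $K$. Pair up opposite occurrences of the terms of all these expressions, leaving just the terms of $E$.

For each pair of occurrences of a term $J$, choose three further symbols, and three points of $J$ that lie in both tails. The points can be chosen greedily to avoid those used by the at most $14$ other pairs at the same two expressions. This defines $P_J$. Subtract it from both expressions, with the signs that cancel $J$. The two signs are opposite, so the sum is unchanged. For an unpaired term use arbitrary unused points and three unused symbols.

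Each remaining term with symbols contains a nonempty subset of the three symbols of exactly one pair. It is determined by that subset, and it occurs once with each sign.
\end{proof}

A \emph{switch} is a pair $(\mathcal T^+,\mathcal T^-)$ of packings with the same edges. Its \emph{value} is the sum of the blocks of $\mathcal T^+$ minus the sum of the blocks of $\mathcal T^-$. The latter are its \emph{negative blocks}.

\begin{lemma}\label{lem:gadget}
For some $u=k^{O(1)}$ with $u\equiv k\pmod{k(k-1)}$, there are decompositions $\mathcal D_1,\dots,\mathcal D_{144}$ of $\Gamma_u$, and $k+27$ points designated as roots, with the following property. Each of the four patterns on these roots is the sum of the values of switches $(\mathcal T_j^+,\mathcal T_j^-)$ with $\mathcal T_j^-\subseteq\mathcal D_j$, for distinct indices $j$. The negative blocks of these switches are distinct, and each is a negative term of the pattern or contains at most three roots.
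\end{lemma}
\begin{proof}
Consider first $(x-y)(a-b)(S-U)$, where $S,U$ are disjoint $(k-2)$-sets. Form a $k\times k$ array with days on the diagonal and points elsewhere. Let the points of its first two rows be $aS$ and $bU$, with $a,b$ in the third column, and let all other entries be new. Adding $x$ to every row and $y$ to every column gives a packing. Interchanging $x$ and $y$ gives another with the same edges, so the two form a switch. Form a second switch by interchanging $a$ and $b$ in the array and reversing the signs. The columns and the last $k-2$ rows cancel, and the two values sum to $(x-y)(a-b)(S-U)$.

Write a $3$-pod as $(x-y)(a-b)(S-S')$ and take a new set $U$. Using separate arrays for $S-U$ and $U-S'$, we express it by four switches with distinct negative blocks. Each term of the pod occurs exactly once among their blocks. Every other block has at most three points of the pod.

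Do this for each of the at most nine pods of a pattern, with disjoint new vertices. A cancelled term $J$ occurs with opposite signs in a switch for $P$ and a switch for $P_J$. Identify the days of its two cliques. The two switches then have only the vertices of this clique in common. Their union, with the clique deleted from both sides, is thus a switch. Merge in this way for each cancelled $J$ in turn.

We obtain at most $36$ switches for each pattern, on $O(k^2)$ vertices in all, with the required negative blocks. Theorem~\ref{thm:complete} extends each $\mathcal T^-$ to a decomposition of $\Gamma_u$.
\end{proof}

\section{The construction}

Put $N=\binom{v-2}{k-2}$, $h=q^{10}$ and $\theta=v^{-0.9}$. Let $w$ be the least integer with $w\geq q^{30}$ and $w\equiv k\pmod{k(k-1)}$. We shall construct one decomposition of $\Gamma_v$ for each of $N$ \emph{colours}.

Partition $Y$ as $Z_0\cup Z_1\cup M$, where $|Z_0|=|Z_1|=q_0$. Let $M_i\subseteq A_i$ correspond to a fixed subset of $\FF q$ of size $q-q_0$. The \emph{cells} are the following $q$-sets: the ordinary groups, the two \emph{main} cells $Z_\alpha\cup M$, and the \emph{mixed} cells $Z_\alpha\cup M_i$. When $q_0=q$, we still regard these as different cells.

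A \emph{support} consists of $k$ disjoint cells, at most one of which is not ordinary. A \emph{piece} on a support is the block set of a resolvable TD$(k,q)$ on its cells. A \emph{slot} is the complete multipartite graph on the cells of a support and a set of $q$ days. Any piece on the support decomposes the slot, with any bijection between its parallel classes and the days.

A \emph{site} is the complete multipartite graph on $u$ disjoint cells, at most one of which is not ordinary, and a set of $q(u-1)/(k-1)$ days. Once its cells are labelled by the points of $\Gamma_u$ and its days are grouped into $q$-sets, each $\mathcal D_j$ divides it into slots. In particular, a site has a decomposition, and by symmetry it has one containing any given clique.

\begin{lemma}\label{lem:skeleton}
Partition the groups into \emph{cores} of between $h$ and $2h$ groups, with $Y$ and $A_1$ in the same core. The edges of $\Gamma_v$ can be partitioned into:
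\begin{enumerate}
\item one \emph{room} for each core, which is a copy of $\Gamma_w$ containing the points of the core, and whose other points, called \emph{auxiliary}, lie in distinct groups among $A_2,\dots,A_m$ outside the core;
\item sites on the cells $A_2,\dots,A_m$, $Z_0\cup M$ and $Z_1\cup M_1$;
\item further cliques, called \emph{loose}.
\end{enumerate}
Every point outside $A_1\setminus M_1$ has only $q^{O(1)}$ edges outside the sites.
\end{lemma}
\begin{proof}
Choose the rooms by Lemma~\ref{lem:dense}(2), applied to $\Gamma_v$ with the pairs inside cores removed. Divide the days into bunches of size $q(u-1)/(k-1)$ and a smaller remainder. By Lemma~\ref{lem:dense}(1), cover the unused edges at this remainder and at $A_1\setminus M_1$ by loose cliques.

Form a \emph{base} host, with block size $u$, whose points are the $m+1$ cells in (2) and whose days are the bunches. Call a base edge \emph{intact} if all edges above it are unused. The intact edges form a graph of deficiency $q^{O(1)}$. The two cells that are not ordinary lie in one core, so the graph above any intact base clique is a site.

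Theorem~\ref{thm:complete} gives a decomposition of $\Gamma_{m'}$ with block size $u$, for some $m'$ between $m+3$ and $m+3+u^2$. Restrict it to the base host, apply Lemma~\ref{lem:dense}(3), and keep the intact cliques. Their union $G'$ has deficiency $q^{O(1)}$. Let $L$ consist of the unused edges of $\Gamma_v$ that are not above $G'$. It is divisible, has maximum degree $q^{O(1)}$, and has no edge inside a cell.

Take $H$ from Lemma~\ref{lem:absorber}, and replace its old vertices by their cells and bunches. By part (3) of that lemma, this creates no multiple edges. Enlarge each clique in the decomposition of $H$ to a base clique by adding $u-k$ new points. Lemma~\ref{lem:dense}(2) maps these to a packing in $G'$ of maximum degree $q^{O(1)}$. Theorem~\ref{thm:complete} decomposes the rest of $G'$, and the graphs above the cliques of this last decomposition are our sites.

Lift each new vertex of $H$ to a vertex above its image. Decompose the graph above each enlarged clique so that the lifted clique of $H$ is included. Then replace the lifted cliques by the image of the decomposition of $L\cup H$. All the resulting cliques are declared loose.
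\end{proof}

For each special pair $e$, in a group $A$, reserve a set $R(e)$ of $k-1$ other ordinary groups of the same core. By Lemma~\ref{lem:dense}(2) in the plain case, we can arrange that the sets $\{A\}\cup R(e)$ share at most one group pairwise, and that each group occurs in them together with at most $q^3$ others. A set of groups is \emph{free} if it lies in one core and no two of its members occur together in this way. We also call a set of points free if its groups are.

For a box $B$, let $\omega(B)$ be the number of loose blocks in $B$ plus a term for each room. If the room has $a$ auxiliary points, and $B$ uses $j\leq2$ groups of its core and $k-j$ groups containing its auxiliary points, the term is $w^2/\binom a{k-j}$. Otherwise it is zero. The sum of $\omega(B)$ is at most $q^{O(1)}v$ over all boxes, and at most $q^{O(1)}$ over the boxes that use $Y$.

Divide the colours into \emph{teams} of $144$, with at most one incomplete team. Each team independently takes a copy of the whole structure, permutes the ordinary groups uniformly at random, and interchanges $Z_0$ and $Z_1$ with probability $1/2$. It also labels the cells of each site at random by the points of $\Gamma_u$. The $j$th colour of the team divides every site into slots by $\mathcal D_j$.

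\begin{lemma}\label{lem:counts}
These choices can be made so that the following statements hold.
\begin{enumerate}
\item Each support carries $(1-\delta)\mu q^{k-2}$ slots, for some $\delta$ with $h/(2m)\leq\delta\leq q^{O(1)}/v$. Here $\mu$ is $1$ for an ordinary support, $1/2$ for one with a main cell, and $1/(2m)$ for one with a mixed cell.
\item For each special pair $e$, every $(k-1)$-set of ordinary groups not containing $e$ equals $R(e)$ in the same number of colours, up to a factor $1\pm v^{-3}$. This number exceeds $v^{20}$.
\item Every set of at most $k-1$ groups is free in at least half the expected number of colours.
\item Prescribe a cell for each named root and a set of $k-27$ cells for the unnamed roots, all distinct and all ordinary except possibly one main cell. Then at least $q^{k-3}m^{-27}$ sites of complete teams are labelled accordingly and have all their other cells ordinary.
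\item For every box $B$, the sum of $\omega(B)$ over the colours is at most $q^{k+O(1)}/v$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $v^{2k}$ counts, each a sum of independent contributions of size at most $v^3$. The expectations in (1)--(4), and the bound in (5), exceed $v^{20}$. By Chernoff's inequality, it suffices to compute expectations.

Suppose that the ordinary slots of a colour cover a fraction $1-\delta_0$ of the pairs of ordinary groups. They cover no pair inside a core, so $(h-2)/m\leq\delta_0\leq q^{O(1)}/v$. The expectation in (1) for an ordinary support is
\[
(1-\delta_0)N\Big/\binom{m-2}{k-2}=(1-\delta_0)(1+O(k^2/m))q^{k-2}.
\]
A cell that is not ordinary is used with probability $\mu$, and counting the ordinary groups that share a slot with it gives the same estimate multiplied by $\mu$.

In (2), the distribution of $R(e)$ is uniform. The expectations in (2) and (3) are at least $N/\binom m{k-1}\geq q^{k-2}/v$. For (4), a team has at least $m^2/(2u^2)$ ordinary sites and at least $m/(2u)$ sites through its main cell. In either case the expectation is
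\[
\Omega\bigl(Nu^{-2}(k-28)!\,m^{-k-25}\bigr)\geq q^{k-2}m^{-27}/k^{O(1)}.
\]
Finally, the boxes form two orbits, and the expectation in (5) is at most $Nq^{O(1)}v/\binom mk$ or $Nq^{O(1)}/\binom m{k-1}$.
\end{proof}

We fix such a choice, and next place the special $k$-sets.

\begin{lemma}\label{lem:special}
The rooms of all colours can be decomposed so that every special $k$-set is a block exactly once and lies inside a core, and every other block of a room has at most two points in its core.
\end{lemma}
\begin{proof}
A special $k$-set is \emph{simple} if it consists of a special pair and $k-2$ points in distinct other ordinary groups. Otherwise it is \emph{rare}. At most $Nq^2/v$ rare sets contain a given special pair, so there are at most $q^3N$ rare sets. Assign each independently to a uniformly random colour in which it is free. We claim that, for each colour and each pair of points, the expected number of rare sets that contain the pair and receive the colour is at most $q^{-2}$.

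Let $\mathcal O$ be an orbit of rare sets under the permutations of the ordinary groups. The number $n(\mathcal O)$ of its free members is the same in every colour. By Lemma~\ref{lem:counts}(3), a member receives a given colour with probability at most $2|\mathcal O|/(Nn(\mathcal O))$. For a pair inside $Y$, summing over the orbits containing it gives at most $2q^2/v$.

Any other pair meets an ordinary group $A$. Among the $t$-sets of ordinary groups in the core of $A$, where $t<k$, at least half are free. This is also true with $Y$ adjoined, if $Y$ is in that core. Hence at most a fraction $4k/h$ of the free members of $\mathcal O$ meet $A$. The expectation is at most $8kq^3/h$, which proves the claim.

By Lemma~\ref{lem:LLL}, we can arrange that rare sets of one colour share no pair. At the same time we can arrange that, for each $e$ and each value of $R(e)$, at most a fraction $4q^{-2}$ of the colours with that value receive a rare set containing $e$.

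Fix a special pair $e$. The colours in which $e$ is uncovered are exactly as numerous as the simple sets containing $e$. Consider the inclusion graph between $(k-1)$-sets and $(k-2)$-sets of ordinary groups not containing $e$. A $(k-1)$-set $R$ supplies the uncovered colours with $R(e)=R$. Their number is $\bar n(1+\eta_R)$, where $\sum_R\eta_R=0$ and $|\eta_R|\leq10q^{-2}$. Each $(k-2)$-set demands $q^{k-2}$ colours.

Start with the flow $\bar n/(k-1)$ on every edge. Let each $R$ distribute the signed amount $\bar n\eta_R$ equally among all $(k-1)$-sets, and equally among the shortest paths to each. The paths have length at most $2k$ and the graph is edge-transitive. So the flow on an edge changes by a fraction at most $20kq^{-2}<1$. We obtain a nonnegative flow that meets all supplies and demands, and hence an integral one.

This gives a bijection between the uncovered colours and the simple sets through $e$, in which each set uses only groups reserved for $e$ in its colour. Do this for every $e$. In each colour, the special sets assigned to it share no pair, and they cover all special pairs.

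Give these sets distinct days in their rooms. Cover every other pair in a core by a clique whose remaining vertices are unused auxiliary points and an unused day. The resulting packing in a room has maximum degree at most $q^{13}\leq\sqrt w$. Theorem~\ref{thm:complete} completes it.
\end{proof}

The blocks of the loose cliques, and the blocks in the rooms that are not special, are called \emph{fillers}. They are transversal. We now prepare the pieces that will occupy the slots.

The cosets of a two-dimensional Reed--Solomon code partition each ordinary box into $q^{k-2}$ pieces. Fix such a partition. For each set $W$ of $k-1$ ordinary groups, partition their product into $q^{k-3}$ cosets in the same way, and arrange these in pairs $\{T,T'\}$. The product of a coset with a further cell is a union of $q$ pieces. To each pair we shall assign an ordinary group $A_\ell\notin W$, and form the \emph{$Y$-bundle}
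\[
(Y\cup M_\ell)\times(T\cup T').
\]
It can be split into pieces in two ways, indexed by $\alpha\in\{0,1\}$. We combine $T$ with the cells $Z_\alpha\cup M$ and $Z_{1-\alpha}\cup M_\ell$, and $T'$ with the cells $Z_{1-\alpha}\cup M$ and $Z_\alpha\cup M_\ell$. Both ways give $q$ pieces on each of the same four supports. If a member of the bundle has a point in $Y$, then for any main cell containing that point, one of the two ways puts the member in a piece on that cell.

The \emph{bundle} of a transversal $k$-set is the $Y$-bundle containing it if it meets $Y$, and the ordinary piece containing it otherwise. Two sets are \emph{equivalent} if they have the same bundle. An equivalence class lies in one box and has at most $4q^3$ members.

\begin{lemma}\label{lem:pieces}
We can choose the groups $A_\ell$, and declare some bundles \emph{spoiled}, so that:
\begin{enumerate}
\item the family $\mathcal X$ of $k$-sets whose bundle is spoiled is $O(\theta)$-sparse;
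\item some family of disjoint pieces, which includes all pieces of all unspoiled bundles, has exactly as many pieces as there are slots on each support.
\end{enumerate}
Statement \textup{(2)} holds whichever way the unspoiled $Y$-bundles are split.
\end{lemma}
\begin{proof}
Treat the pairs of cosets in turn, taking those over the same $W$ consecutively. Choose $\ell$ uniformly among the values for which the $Y$-bundle is disjoint from the earlier ones. An ordinary piece is \emph{hit} if it meets a $Y$-bundle. Stop if the union of the hit pieces ceases to be $v^{-0.95}$-sparse, or if some $(W,\ell)$ is chosen more than $(1+v^{-0.92})q^{k-3}/(2m)$ times.

Until we stop, at most $k+2q^2v^{0.05}$ values are excluded at each step. So each available value has probability between $1/m$ and $(1+v^{-0.93})/m$. A given ordinary piece can be hit by at most $kq^2$ choices. By $(*)$ and Chernoff's inequality, the process stops early with probability $O(1/v)$.

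An ordinary box contains at most $2kq^k/m$ members of $Y$-bundles. Thus at most a fraction $4kq^3/m$ of its pieces are hit, and at most this fraction of the pairs over $W$ are excluded from a given $A_\ell\notin W$. By Chernoff's inequality, we may assume that each $(W,\ell)$ is chosen at least $(1-q^4/m)q^{k-3}/(2m)$ times.

Discard the hit pieces and declare them spoiled. Each support now carries between $1-q^4/m$ and $1+v^{-0.92}$ times $\mu q^{k-2}$ pieces. By Lemma~\ref{lem:counts}(1), this exceeds its number of slots, by at most $2v^{-0.92}\mu q^{k-2}$. Declare each remaining bundle spoiled independently with probability $\theta$. By $(*)$ and Chernoff's inequality, some outcome satisfies (1) and spoils at least a fraction $\theta/2$ of the pieces on each support. Discard the surplus from among these.
\end{proof}

\begin{lemma}\label{lem:fillers}
Without changing the slots or the special blocks, we can arrange that the fillers of all colours lie outside $\mathcal X$ and are pairwise inequivalent, and that the family $\mathcal X'$ of sets equivalent to a filler is $q^{O(1)}\theta$-sparse.
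\end{lemma}
\begin{proof}
Apply a random permutation of the auxiliary points to the decomposition of each room. Then, in each colour, apply an independent random permutation to each ordinary group other than the image of $A_1$. This preserves the slots. Inside each room, undo these last permutations on its core, which restores the special blocks. Finally, give each filler an independent random label from a set of size $\lceil\theta v\rceil$.

Each filler depends on $q^{O(1)}$ of these variables, and each variable affects $q^{O(1)}$ fillers. Given the permutations of the auxiliary points, at least $k-2$ points of a filler are independent and uniform in their groups. By Lemma~\ref{lem:counts}(5), the expected number of fillers in a box is at most $q^{k+O(1)}/v$, and the expected number equal to a given set is at most $q^{O(1)}/v$. The bad events are:
\begin{enumerate}
\item[(a)] a filler lies in $\mathcal X$;
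\item[(b)] two fillers are equivalent;
\item[(c)] two fillers have the same label, and their equivalence classes have members with $k-1$ common points.
\end{enumerate}
Fix a filler. Event (a) has probability $O(q^2\theta)$. Events (b) and (c), with the fillers that share no variable with it, have total probability at most $q^{O(1)}/(\theta v)$. There are $q^{O(1)}$ other fillers, all of the same colour, and so each shares at most one point with it. For each of these, (b) has probability at most $4q^3(q-1)^{3-k}$, and (c) has probability at most $1/(\theta v)$.

As $\theta v=v^{0.1}$, Lemma~\ref{lem:LLL} gives an outcome with no bad event and with at most $\theta q^k$ fillers in each box. By (c), a given $(k-1)$-set lies in members of at most $\lceil\theta v\rceil$ classes of fillers. Thus $\mathcal X'$ is $O(q^3\theta)$-sparse.
\end{proof}

Fill the slots with the pieces of Lemma~\ref{lem:pieces}, by any bijection on each support. We obtain $N$ decompositions of $\Gamma_v$. Let $E$ be the sum of all $k$-sets minus the sum of all their blocks. It depends neither on the bijections nor on how the unspoiled $Y$-bundles are split.

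Every pair lies in exactly $N$ of the $k$-sets, so $E$ is a trade. Its coefficient is $-1$ on the fillers, $+1$ on a subset of $\mathcal X$, and $0$ elsewhere. Lemmas~\ref{lem:pods} and~\ref{lem:patterns} write $E$ as a sum of patterns. Their sets $K$, and the family $\mathcal X\cup\mathcal X'$, are $\rho$-sparse for $\rho=v^{-0.8}$.

To \emph{place} a pattern, we substitute points for its symbols and choose a site of a complete team. We then choose one point in each cell of the site, and one day in each of its $q$-sets of days. These form a copy of $\Gamma_u$, and we require its roots to be those of the pattern, with the right names. The switches of Lemma~\ref{lem:gadget} for the pattern are carried to this copy. Each of their negative cliques lies in a slot of the corresponding colour of the team.

\begin{lemma}\label{lem:place}
The patterns can be placed in distinct sites without mixed cells, so that all negative blocks of their switches lie outside $\mathcal X$ and are pairwise inequivalent.
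\end{lemma}
\begin{proof}
Assign to each point of $Y$ a main cell containing it. For each prescription in Lemma~\ref{lem:counts}(4), list $\lceil q^{k-3}m^{-27}\rceil$ suitable sites. Substitute independent uniform points of $A_1\cup\dots\cup A_m$ for the symbols. If the roots of a pattern lie in distinct groups, they determine a list. One further variable for each pattern selects a uniform entry of its list, and a uniform point in each cell that does not hold a root. A pattern depends on $28$ variables, and a variable affects at most eight patterns.

The negative terms without symbols are the fillers, which are already as required. A negative block is of the \emph{first kind} if it is a term with symbols, and of the \emph{second kind} if it has at most three roots. The bad events are:
\begin{enumerate}
\item[(a)] two roots of a pattern lie in one group;
\item[(b)] two patterns select the same site;
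\item[(c)] a block of either kind lies in $\mathcal X\cup\mathcal X'$;
\item[(d)] two such blocks are equivalent.
\end{enumerate}
Events (b)--(d) refer only to patterns for which (a) fails. Event (a) has probability $O(k/m)$.

A given site is selected by an expected number of at most
\[
\rho q^k\cdot m^{-27}/(q^{k-3}m^{-27})=\rho q^3
\]
patterns. This bounds (b) for patterns with no common variable. For two patterns with a common variable, (b) has probability at most the reciprocal of the list length.

For a block of the first kind, expose all but one of its symbols. This shows that (c) has probability at most $2\rho$. A block of the second kind has at least $k-3$ points that are uniform in their groups, so (c) has probability at most $q^3\rho$.

By \eqref{eq:lambda}, a given set has expected multiplicity $k^{O(1)}\rho$ as a block of the first kind. As a block of the second kind, it can arise only in the at most $q^{k-2}$ slots on its box that have no mixed cell. Its expected multiplicity is thus at most $q^{k-2}\cdot\rho q^3\cdot q^{3-k}=\rho q^4$. So, for a given block, the events (d) with patterns sharing no variable with its own have total probability at most $q^{O(1)}\rho$.

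There remain $k^{O(1)}$ other blocks. Two negative blocks of one pattern lie in different boxes. Of two blocks of the first kind, one has a symbol that the other lacks, so they lie in one box with probability at most $k/m$. A block of the second kind is equivalent to a given block of another pattern with probability at most $4q^3/q^{k-3}$.

The bad events at each variable thus have total probability at most $q^{O(1)}\rho$, and Lemma~\ref{lem:LLL} applies.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following statements hold for all $k\geq3$ and $v\geq k^C$.
\begin{enumerate}
\item An LS$(2,k,v)$ exists if and only if $k-1\mid v-1$ and $k(k-1)\mid v(v-1)$.
\item An LRS$(2,k,v)$ exists if and only if $v\equiv k\pmod{k(k-1)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are necessary for a single system. For sufficiency, suppose first that $k\geq k_0$, and place the patterns by Lemma~\ref{lem:place}. The negative cliques lie in distinct slots, and their blocks have distinct unspoiled bundles.

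For each negative clique, split its bundle so that the piece containing its block has the same support as its slot. Put that piece in the slot, and give the parallel class of the block the day of the clique. Fill the other slots with the remaining pieces. We have $N$ decompositions of $\Gamma_v$, which contain the negative sides of all the switches.

Perform the switches. Those of one colour lie in different sites, so each colour is still a decomposition of $\Gamma_v$. The sum of all blocks has increased by $E$. Hence every $k$-set is now a block exactly once.

For each of the finitely many $k<k_0$, it suffices to treat all sufficiently large $v$ and then increase $C$. Statement (1) is then a case of~\cite[Theorem~1.2]{K2}. For (2) we use the following theorem of Keevash~\cite[Theorem~3.3]{Kcol}.

Let $H$ be a fixed uniform hypergraph with a partition of its vertices. Let $G$ have corresponding parts, of sizes between $2^{-50|V(H)|^3}n$ and $n$, where $n$ is sufficiently large. The \emph{index} of a set lists the sizes of its intersections with the parts. Let the edges of $G$ be all sets whose index is that of an edge of $H$. The \emph{degree vector} of a set lists, for each index, the number of edges containing it. If the degree vector of each set in $G$ is an integer combination of the degree vectors of sets of the same index in $H$, then $G$ decomposes into copies of $H$ that respect the parts.

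Let $H$ have parts $A,B,\{z\}$ of sizes $k,k-2,1$. Its edges are $A$, the sets $B\cup\{a,a'\}$, and the sets $B\cup\{a,z\}$, where $a,a'\in A$ are distinct. Let $G$ have parts of sizes $v$, $v-2$ and $(v-1)/(k-1)$. Regard the $(k-2)$-subsets of the second part as colours, and the third part as days. A decomposition of $G$ is then an LRS$(2,k,v)$.

Put $y_j=\binom{v-2-j}{k-2-j}$. A set that lies in an edge has one of the indices below. Its degree vector in $G$ is the stated multiple of the degree vector in $H$:
\[
\begin{array}{c|c|c|c}
\text{index} & (i,j,0),\ i\leq2 & (i,j,1),\ i\leq1 & (i,0,0),\ i\geq3\\
\hline
\text{multiple} & y_j\binom{v-i}{2-i}\big/\binom{k-i}{2-i} & y_j(v/k)^{1-i} & \binom{v-i}{k-i}
\end{array}
\]
These are integers when $v\equiv k\pmod{k(k-1)}$, so the theorem applies.
\end{proof}

\begin{cor}
For admissible $v\geq k^C$, the binary words of length $v$ and weight $k$ can be partitioned into $\binom{v-2}{k-2}$ codes of minimum distance at least $2k-2$, and into no fewer.
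\end{cor}
\begin{proof}
The members of a large set are such codes. The $\binom{v-2}{k-2}$ words through two fixed positions must lie in different codes.
\end{proof}

\section{Concluding remarks}

We have not computed $C$. For $k\geq k_0$ the proof is independent of Keevash's theorems, but its exponent is large. For $k<k_0$ we rely on his work, and obtain no numerical bound. In particular, the exact spectrum for $k=4$ is not determined here.

By Fisher's inequality, the least order $v>k$ of an LS$(2,k,v)$ is at least $k^2-k+1$. By Theorem~\ref{thm:main}, the least order of an LRS$(2,k,v)$ is at most $k^C+k^2$. Both are therefore $k^{\Theta(1)}$, and it would be interesting to know whether the exponent is the same as for a single Steiner system.

A natural next problem is to obtain a bound $v\geq k^{C(t)}$ for large sets of systems $S(t,k,v)$. Reed--Solomon codes supply pieces of every strength, and pods are defined for every $t$. Our treatment of the special sets, however, uses a bipartite matching for each special pair, and would need a different argument when $t\geq3$.

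\end{document}
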